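\documentclass[reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[all]{xy}

\title[Smooth structures and factorization homology]{On the detection of smooth structures by factorization homology in chain complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{constr}[subsubsection]{Construction}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{recoll}[subsubsection]{Recollections}

\newcommand{\kk}{\Bbbk}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Sph}{\mathbb{S}}
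\newcommand{\unit}{\mathbf{1}}
\newcommand{\Spc}{\mathcal{S}}
\newcommand{\DCat}{\mathcal{D}}
\newcommand{\FCat}{\mathcal{F}}
\newcommand{\UCat}{\mathcal{U}}
\newcommand{\Disc}{\mathit{Disc}}
\newcommand{\Alg}{\mathit{Alg}}
\newcommand{\CAlg}{\mathit{CAlg}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\begin{abstract}
We determine which simply connected closed smooth manifolds are distinguished by factorization homology with coefficients in chain complexes over $\FF_p$.
We prove that two such manifolds have isomorphic factorization homology groups, for all weight graded disc algebras,
if and only if their presheaves of framed configuration spaces become equivalent after $p$-completion.
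In particular, every exotic sphere with a nonzero class in the cokernel of the $J$-homomorphism is separated from the standard sphere
by the parity of the dimension of such a homology group.

We also prove that integral factorization homology, regarded as a symmetric monoidal functor, determines a simply connected closed manifold of dimension $n\geq 5$
up to connected sum with a homotopy sphere which bounds a parallelizable manifold, and hence up to diffeomorphism when $n$ is even.
Both proofs rely on the $E_\infty$-Hopf structure carried by the cochains of configuration spaces.
\end{abstract}

\maketitle

\section*{Introduction}

\setcounter{section}{-1}

The purpose of this paper is to determine how much of a closed manifold $M$ is seen by its factorization homology $\int_M A$ when the disc algebra $A$ is a chain complex.
This is the setting in which factorization homology generalizes Hochschild homology, and in which it produces numerical invariants.

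The classical computations only return invariants of the homotopy type and of the tangent bundle.
This is the case for commutative algebras and for the chains on iterated loop spaces~\cite{AyalaFrancis}.
The stable homotopy type of configuration spaces, which governs the case of free algebras, is a homotopy invariant~\cite{AouinaKlein},
and the layers of the stable embedding tower are tangential homotopy invariants~\cite{Malin}.
The real homotopy type of configuration spaces is a homotopy invariant as well for simply connected closed manifolds~\cite{CamposWillwacher,Idrissi}.

More is known for nonlinear coefficients. The universal case is the presheaf of spaces $E_M = \Emb(-,M)$ on the category of disjoint unions of discs.
Knudsen--Kupers proved that this presheaf distinguishes certain exotic spheres~\cite{KnudsenKupers}.
Krannich--Kupers--Mezher proved, by a form of Atiyah duality, that it detects the class of a homotopy sphere in the cokernel of the $J$-homomorphism~\cite{KrannichKupersMezher}.
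But these classes come from stable homotopy groups of spheres, which are killed by the passage to chains.
To our knowledge, no disc algebra in chain complexes over a field, graded or not, was known to distinguish two tangentially homotopy equivalent simply connected closed manifolds.

We prove that nothing is lost by the passage to chains, apart from a completion.
In a first step, we work over $\FF_p$. We show that simply connected closed manifolds $M$ and $N$ have isomorphic factorization homology groups for all weight graded disc algebras
if and only if the $p$-completions of $E_M$ and $E_N$ are equivalent (Theorem~\ref{thm:main}). We do not require any naturality from these isomorphisms.
We deduce that, for any homotopy sphere $\Sigma$ whose class in the cokernel of $J$ has a nonzero $p$-component,
there is an algebra $A$ such that one of the Betti numbers of $\int_\Sigma A$ is odd whereas the same Betti number of $\int_{S^n} A$ is even (Corollary~\ref{cor:spheres}).
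This applies to the exotic $8$-sphere for $p=2$, and gives examples at every prime.
Recall that all homotopy spheres of a given dimension have the same tangent bundle~\cite{RayPedersen}.

In a second step, we work over $\ZZ$ and we retain the compatibility of factorization homology with tensor products.
We show that an equivalence of symmetric monoidal functors $\int_M\simeq\int_N$ forces $M$ to be diffeomorphic to $N\#\Sigma$ with $\Sigma\in bP_{n+1}$,
when our manifolds are simply connected and closed of dimension $n\geq 5$ (Theorem~\ref{thm:integral}).
Thus, this functor is a complete diffeomorphism invariant in even dimensions.

Our starting point is the idea of Fresse--Guerra~\cite{FresseGuerra} to record the cochains of an operad as a homotopy coherent diagram of $E_\infty$-algebras, indexed by composition schemes.
Such a diagram can be used in two ways: one can go back to spaces termwise, as in Mandell's theory~\cite{Mandell}, or one can forget the $E_\infty$-structures and form a bar or cobar complex.
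We do both for the comodule of the cochains of $E_N$, and we compare the results.
We obtain a complex $R(M,N)$ which is defined by linear data, but which is also the cochain algebra of the space of $p$-adic maps from $E_M$ to $E_N$.
If there is no such map, then this complex is acyclic, and its unit bounds over a finite diagram of discs.
We then encode this finite diagram in a single disc algebra, by using the vanishing of the higher Hochschild homology of perfect rings.

Several ingredients have antecedents.
The identification of $R(M,N)$ with a cochain algebra is a form of the convergence theorems of Bousfield, Morel and Shipley~\cite{Bousfield,Morel,Shipley}.
The duality argument of~\S\ref{subsec:duality} is a $p$-complete version of the one of~\cite{KrannichKupersMezher}.
The encoding of diagrams by modules with rational gradings is inspired by the coherent-constructible correspondence~\cite{FLTZ,Vaintrob},
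and the vanishing property of perfect rings is well known (see~\cite{BhattScholze}).

Our results have the following limits. The weights of the algebras of Corollary~\ref{cor:spheres} are rational numbers, and we do not know whether one can dispense with this grading.
We get these algebras by a compactness argument, with no bound on their size. We make no claim about the detection of the spheres of $bP_{n+1}$.

\medskip
We collect the results that we quote in a preliminary section.
We study the complex $R(M,N)$ in Section~\ref{sec:comodules}, we construct our disc algebras in Section~\ref{sec:Betti},
and we address the integral case in Section~\ref{sec:integral}.
We check in an appendix that the retraction constructed by Mandell in~\cite{MandellIntegral} is coherent enough to be applied to diagrams.

\medskip
We use the language of $\infty$-categories, so that all limits, colimits and tensor products are derived.
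We denote by $\Spc$ the $\infty$-category of spaces, by $\DCat(\kk)$ the $\infty$-category of chain complexes over a ring $\kk$,
and by $\CAlg(\kk)$ the $\infty$-category of $E_\infty$-algebras over $\kk$.
We fix $n\geq 3$. All manifolds are smooth, oriented, without boundary and of dimension $n$, and all embeddings and diffeomorphisms preserve orientations.
The letters $M$ and $N$ always denote simply connected closed manifolds.

\section{Background}

We review the properties of factorization homology, of completions and of Thom spectra that we use in the paper. This section contains no new result.

\subsection{Recollections on disc algebras and factorization homology}\label{subsec:fh}

Let $\Disc$ be the $\infty$-category whose objects are the manifolds diffeomorphic to a finite disjoint union of copies of $\RR^n$, and whose mapping spaces are the spaces of embeddings.
To a manifold $X$, we associate the presheaf $E_X(U) = \Emb(U,X)$ on $\Disc$.
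If $U$ has $k$ components, then $E_X(U)$ is equivalent to a principal $SO(n)^k$-bundle over the ordered configuration space $\Conf_k(X)$.
Hence, the spaces $E_M(U)$ are connected, nilpotent, and equivalent to finite complexes.

For a functor $Z$ from $\Disc$ to a presentably symmetric monoidal $\infty$-category $\mathcal{C}$, we set
\begin{equation*}
\int_X Z = \colim_{U\in\Disc_{/X}} Z(U).
\end{equation*}
This object is also the coend of $E_X$ and $Z$. In particular, we have $\int_X\Emb(U,-)\simeq E_X(U)$.

A disc algebra is a symmetric monoidal functor $\Disc\rightarrow\mathcal{C}$, or equivalently, an algebra over the operad of the spaces $\Emb(\coprod_r\RR^n,\RR^n)$.
These algebras form a symmetric monoidal $\infty$-category $\Alg(\mathcal{C})$, and the lax symmetric monoidal functors carry disc algebras to disc algebras.
We use the following statements (see~\cite{AyalaFrancis,AyalaFrancisPrimer} and~\cite[\S 5.5]{Lurie}):
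\begin{enumerate}
\item[(F1)]
The $\infty$-category $\Disc_{/X}$ is sifted. Hence $\int_X: \Alg(\mathcal{C})\rightarrow\mathcal{C}$ is symmetric monoidal and preserves sifted colimits.
\item[(F2)]
For a collar gluing $X = X'\cup_{Y\times\RR}X''$, the object $\int_X A$ is the tensor product of $\int_{X'}A$ and $\int_{X''}A$ over $\int_{Y\times\RR}A$.
\item[(F3)]
If $\Lambda$ is an $E_\infty$-algebra, then $\int_X\Lambda$ is the colimit $X\otimes\Lambda$, in $E_\infty$-algebras, of the constant diagram of shape $X$.
\end{enumerate}

A weight graded disc algebra is a disc algebra in the $\infty$-category of $\QQ$-graded objects of $\DCat(\FF_p)$, where the weights do not contribute to signs.
We write $(\int_X A)_w$ for the component of weight $w\in\QQ$ of its factorization homology.

\subsection{Recollections on completions}\label{subsec:completions}

A space is $p$-finite when it has finitely many components, each with finitely many nontrivial homotopy groups, and these groups are finite $p$-groups.
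These spaces form a subcategory $\Spc_p\subset\Spc$, closed under finite limits.
The limit functor $\Pro(\Spc_p)\rightarrow\Spc$ has a left adjoint $Y\mapsto Y^{pro}$, and we denote the limit of $Y^{pro}$ by $Y^{\wedge}_p$.
We call $p$-equivalence a map which induces an isomorphism on $H_*(-;\FF_p)$. We use the following statements:
\begin{enumerate}
\item[(C1)]
If $Y$ is connected, nilpotent and of finite type, then $Y\rightarrow Y^{\wedge}_p$ is the Bousfield--Kan $p$-completion.
This map is a $p$-equivalence, and the completion preserves the fiber sequences of such spaces (see~\cite{BousfieldKan} and~\cite[\S 2]{BoavidaHorel}).
\item[(C2)]
A cofiltered limit of nonempty $p$-finite spaces is nonempty (see~\cite{Sullivan} and~\cite[\S 3.2]{LurieDAG}).
\item[(C3)]
The functor $C^*(-;\FF_p)$ carries the pullbacks of $p$-finite spaces to pushouts in $\CAlg(\FF_p)$.
This is the Eilenberg--Moore theorem in the form of~\cite{Dwyer}, applied over each component of the base, since a finite $p$-group acts nilpotently on any $\FF_p$-vector space.
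\end{enumerate}

\subsection{Recollections on Atiyah duality and surgery}\label{subsec:surgery}

Let $X$ be a closed manifold with tangent bundle $\tau$. We write $X^{-\tau}$ for the Thom spectrum of $-\tau$, we write $X_+$ for the suspension spectrum of $X$ with a disjoint base point, and $\Sph$ for the sphere spectrum.
The collapse of $X\times X$ onto a tubular neighborhood of the diagonal gives a pairing $X^{-\tau}\wedge X_+\rightarrow X_+\rightarrow\Sph$. We use the following statements:
\begin{enumerate}
\item[(S1)]
This pairing is perfect, and the Pontryagin--Thom class $c_X\in\pi_0(X^{-\tau})$ is dual to the augmentation $X_+\rightarrow\Sph$ (see~\cite{Atiyah,DoldPuppe}).
\item[(S2)]
Assume $n\geq 5$. If a homotopy equivalence $M\rightarrow N$ is covered by an isomorphism of oriented tangent bundles which carries $c_M$ to $c_N$,
then $M$ is diffeomorphic to $N\#\Sigma$, where $\Sigma$ belongs to the group $bP_{n+1}$ of the homotopy spheres that bound parallelizable manifolds (see~\cite{Novikov} and~\cite[Chapter II]{Browder}).
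\item[(S3)]
The group $bP_{n+1}$ is trivial for $n$ even. Every homotopy $n$-sphere $\Sigma$ admits a stable framing,
and its framed bordism class has a well-defined image $[\Sigma]$ in the cokernel of $J: \pi_n(SO)\rightarrow\pi_n(\Sph)$.
These classes form a subgroup of index at most $2$ (see~\cite{KervaireMilnor}).
\end{enumerate}

\section{The $E_\infty$-Hopf comodule of a manifold}\label{sec:comodules}

We define the complex $R(M,N)$ in the first subsection of this section, and we prove that it is acyclic unless there is a $p$-adic map from $E_M$ to $E_N$.
We prove in the second subsection that any such map is an equivalence and preserves Pontryagin--Thom classes.

\subsection{The definition of the comodule and of its bar complex}

The Segal $E_\infty$-Hopf cooperads of~\cite{FresseGuerra} are diagrams of $E_\infty$-algebras indexed by trees.
We only need the corresponding notion of comodule, over the cochains of a fixed operad, and in this case we can take $\Disc$ itself as an indexing category.

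\begin{defn}\label{defn:comodule}
An $E_\infty$-Hopf comodule over $\kk$ is a functor $\Disc\rightarrow\CAlg(\kk)$.
The $E_\infty$-Hopf comodule of $N$ is the functor $U\mapsto C^*(E_N(U);\kk)$.
For $\kk = \FF_p$, we forget the $E_\infty$-structures and we form the complex
\begin{equation*}
R(M,N) = \colim_{U\in\Disc_{/M}} C^*(E_N(U);\FF_p)\in\DCat(\FF_p).
\end{equation*}
\end{defn}

This colimit is computed by the two-sided bar complex of the chains of $E_M$, of the chains of $\Disc$ and of the cochains of $E_N$.
We bring the $E_\infty$-structures back to get the next statement.

\begin{prop}\label{prop:existence}
If $R(M,N)$ is not acyclic, then there is a map of presheaves $E_M\rightarrow (E_N)^{\wedge}_p$.
\end{prop}

\begin{proof}
The forgetful functor $\CAlg(\FF_p)\rightarrow\DCat(\FF_p)$ preserves sifted colimits.
By~(F1), the complex $R(M,N)$ therefore underlies the colimit of the same diagram in $\CAlg(\FF_p)$.

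By~(C3), the functor $C^*: \Spc_p^{op}\rightarrow\CAlg(\FF_p)$ preserves finite colimits.
Its extension to $\Pro(\Spc_p)^{op}$, given by $C^*(\{Z_\beta\}) = \colim_\beta C^*(Z_\beta)$, accordingly preserves all colimits.
The natural map $C^*(Y^{pro})\rightarrow C^*(Y)$ is an equivalence for every space $Y$, because the spaces $K(\FF_p,j)$ are $p$-finite.
We obtain $R(M,N)\simeq C^*(Z)$, where
\begin{equation*}
Z = \{Z_\beta\} = \lim_{U\in(\Disc_{/M})^{op}} E_N(U)^{pro}\in\Pro(\Spc_p).
\end{equation*}
If some $Z_\beta$ is empty, then the algebra $C^*(Z)$ receives a morphism from the zero algebra, and is acyclic.
Hence all $Z_\beta$ are nonempty, and $\lim_\beta Z_\beta$ is nonempty by~(C2).
The limit functor $\Pro(\Spc_p)\rightarrow\Spc$ is a right adjoint, so that
\begin{equation*}
\lim_\beta Z_\beta\simeq\lim_{U\in(\Disc_{/M})^{op}} E_N(U)^{\wedge}_p\simeq\Map(E_M,(E_N)^{\wedge}_p).\qedhere
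\end{equation*}
\end{proof}

\subsection{The application of Atiyah duality}\label{subsec:duality}

We first express the pairing of~\S\ref{subsec:surgery} in terms which make sense for any presheaf.

\begin{constr}\label{constr:pairing}
Let $P$ be a presheaf of spaces on $\Disc$. Let $G = SO(n)\simeq\Emb(\RR^n,\RR^n)$. We form the spaces of homotopy orbits
\begin{gather*}
X_P = P(\RR^n)_{hG},\qquad C_P = P(\RR^n\amalg\RR^n)_{hG^2},\\
S_P = \bigl(P(\RR^n)\times\Emb(\RR^n\amalg\RR^n,\RR^n)\bigr)_{hG^3}.
\end{gather*}
The map $X_P\rightarrow BG$ classifies an oriented vector bundle $\tau$.
We can identify $S_P$ with the sphere bundle of $\tau$, because $\Emb(\RR^n\amalg\RR^n,\RR^n)_{hG^2}\simeq\Conf_2(\RR^n)\simeq S^{n-1}$.
The restriction maps of $P$ give a square
\begin{equation*}
\xymatrix{ S_P\ar[r]\ar[d] & C_P\ar[d] \\ X_P\ar[r]^-{\Delta} & X_P\times X_P, }
\end{equation*}
which commutes naturally in $P$, because the restriction of an embedding $\RR^n\amalg\RR^n\rightarrow\RR^n$ to either summand is an equivalence in $\Disc$.
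We pull back $-\tau$ along the first projection of $X_P\times X_P$, we pass to Thom spectra, and we take vertical cofibers.
The left-hand cofiber is $(X_P)_+$. We denote the right-hand cofiber by $Q_P$. We get a natural zigzag
\begin{equation}\tag{$*$}\label{eqn:zigzag}
X_P^{-\tau}\wedge(X_P)_+\rightarrow Q_P\leftarrow(X_P)_+\rightarrow\Sph.
\end{equation}

For $P = E_M$, we have $X_P\simeq M$ and $\tau$ is the tangent bundle.
Our square is then the homotopy pushout which decomposes $M\times M$ into a tubular neighborhood and the complement of the diagonal.
Hence, the backward map of~(\ref{eqn:zigzag}) is an equivalence, and the composite is the pairing of~(S1).
\end{constr}

\begin{lemm}\label{lemm:duality}
\begin{enumerate}
\item
Let $P = (E_N)^{\wedge}_p$ and let $f: E_M\rightarrow P$ be any map. The induced maps $M\rightarrow X_P\leftarrow N$ are $p$-equivalences,
and the classes $c_M$ and $c_N$ have the same image in $\pi_0((X_P^{-\tau})^{\wedge}_p)$.
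\item
Any map $E_M\rightarrow E_N$ induces a homotopy equivalence $M\rightarrow N$, covered by an isomorphism of oriented tangent bundles which carries $c_M$ to $c_N$.
\end{enumerate}
\end{lemm}

\begin{proof}
Homotopy orbits and Thom spectra preserve $p$-equivalences.
Hence $E_N\rightarrow P$ induces a $p$-equivalence $N\rightarrow X_P$ and identifies the $p$-completions of the zigzags~(\ref{eqn:zigzag}) of $E_N$ and $P$.
The map $f$ therefore gives maps
\begin{equation*}
a: (M^{-\tau})^{\wedge}_p\rightarrow(N^{-\tau})^{\wedge}_p,\qquad b: (M_+)^{\wedge}_p\rightarrow(N_+)^{\wedge}_p,
\end{equation*}
which preserve the pairings and the augmentations.

The pairing of $M$ is perfect, so that $b$ is injective in mod $p$ homology, and $b^*: H^*(N;\FF_p)\rightarrow H^*(M;\FF_p)$ is surjective.
In particular, the map $b^*$ is bijective in degree $n$.
But $b^*$ is a ring morphism, since it comes from the maps of spaces $M\rightarrow X_P\leftarrow N$.
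Poincar\'e duality in $N$ then implies that $b^*$ is injective. Thus $b$ is an equivalence.

The class $a(c_M)$ is dual to a map $(N_+)^{\wedge}_p\rightarrow\Sph^{\wedge}_p$ whose composite with $b$ is the augmentation of $M$.
This map is the augmentation of $N$, since $b$ is an equivalence, and we get $a(c_M) = c_N$ by~(S1).

In the second assertion, the map $M\rightarrow N$ lies over $BG$, and is a $p$-equivalence for all $p$ by the first assertion.
It is a homotopy equivalence because our spaces are simply connected finite complexes. We then repeat the last argument without completions.
\end{proof}

\begin{lemm}\label{lemm:all-arities}
Any map $f: E_M\rightarrow P = (E_N)^{\wedge}_p$ is a $p$-equivalence on every object of $\Disc$.
\end{lemm}

\begin{proof}
We argue by induction on the number of components. The case of the empty manifold is trivial.
The map $E_M(\RR^n)\rightarrow P(\RR^n)$ is a map of principal $G$-bundles over the $p$-equivalence $M\rightarrow X_P$, and is a $p$-equivalence since $G$ is connected.

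Assume that the claim holds for $U$. For a presheaf $P'$ and a point $x\in P'(U)$, let $F(P',x)$ be the fiber of $P'(U\amalg\RR^n)\rightarrow P'(U)$ over $x$.
We regard $x$ as a map $E_U\rightarrow P'$, and we get a natural square
\begin{equation*}
\xymatrix{ F(E_U,\mathit{id})\ar[r]\ar[d] & F(P',x)\ar[d] \\ E_U(\RR^n)\ar[r] & P'(\RR^n). }
\end{equation*}
Let $T\subset U$ consist of one point in each component.
For $P' = E_X$, this square is equivalent to the square formed by the oriented frame bundles of $U\setminus T$, of $X\setminus x(T)$, of $U$ and of $X$, and hence is a homotopy pushout.
For $P' = P$, we can assume that $x$ comes from $E_N(U)$, since $P(U)$ is connected, and the square is a pushout on mod $p$ chains by~(C1).

We now pick $x\in E_M(U)$. The map $f$ compares the squares of $(E_M,x)$ and of $(P,f(x))$.
It is the identity on the left-hand column and a $p$-equivalence on the lower right-hand corner.
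Hence $F(E_M,x)\rightarrow F(P,f(x))$ is a $p$-equivalence.
By~(C1), the map $E_M(U\amalg\RR^n)^{\wedge}_p\rightarrow P(U\amalg\RR^n)$ is then a map of fibrations which is an equivalence on bases and on fibers. This proves the claim for $U\amalg\RR^n$.
\end{proof}

We record the outcome of these verifications.

\begin{thm}\label{thm:acyclic}
If $R(M,N)$ is not acyclic, then the presheaves $(E_M)^{\wedge}_p$ and $(E_N)^{\wedge}_p$ are equivalent.\qed
\end{thm}

We have the following consequence of Lemma~\ref{lemm:duality} for homotopy spheres.

\begin{prop}\label{prop:cokerJ}
If $\Sigma$ is a homotopy sphere such that $(E_\Sigma)^{\wedge}_p\simeq(E_{S^n})^{\wedge}_p$, then the $p$-component of $[\Sigma]\in\coker J$ vanishes.
\end{prop}

\begin{proof}
We apply Lemma~\ref{lemm:duality} with $M = \Sigma$ and $N = S^n$.
The classifying space of the simply connected covering of $BGL_1(\Sph^{\wedge}_p)$ plays the role of a target for the $J$-homomorphism:
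this covering is $p$-complete, so that the map from $BSO$ which classifies the completed stable spherical fibration extends over $BSO^{\wedge}_p$.
Hence, a null-homotopy of the map $X_P\rightarrow BSO^{\wedge}_p$ determined by $\tau$ gives a Thom class $t: (X_P^{-\tau})^{\wedge}_p\rightarrow(\Sph^{-n})^{\wedge}_p$.

The bounding framing of $S^n$ gives such a null-homotopy on $S^n$. It extends to $X_P$, because $S^n\rightarrow X_P$ is a $p$-equivalence.
For this choice, we have $t(c_\Sigma) = t(c_{S^n}) = 0$ in $\pi_n(\Sph)\otimes\ZZ_p$.
The restriction of our null-homotopy to $\Sigma$ differs from the null-homotopy given by a stable framing $\varphi$ by a map $\Sigma\rightarrow SO^{\wedge}_p$,
that is, by an element $\gamma\in\pi_n(SO)\otimes\ZZ_p$.
This change adds to the Thom class the composite of the collapse onto the top cell with $\pm J(\gamma)$.
We get $[\Sigma,\varphi]\pm J(\gamma) = t(c_\Sigma) = 0$, as required.
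\end{proof}

\section{The Betti numbers of mod $p$ factorization homology}\label{sec:Betti}

We now convert the acyclicity of $R(M,N)$ into a numerical statement.
We prove in the first subsection that a finite limit of factorization homology complexes is a weight component of the factorization homology of a single algebra.
We construct a suitable finite diagram of algebras in the second subsection, and we put our results together in the third one.
We write $\DCat = \DCat(\FF_p)$ in this section, and $X$ denotes a connected closed manifold.

\subsection{The realization of finite limits by weight graded algebras}

Factorization homology does not commute with limits of algebras.
We get around this problem by spreading our diagram over the perfection of an affine space.

\begin{constr}\label{constr:filtered}
We fix $m\geq 1$ and we set $[m] = \{1,\dots,m\}$.
Let $\FCat$ be the $\infty$-category of functors from the poset $(\QQ^m,\leq)$ to $\DCat$, with the Day convolution product.
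Let $\mathcal{G}$ be the $\infty$-category of $\QQ^m$-graded objects of $\DCat$.
The forgetful functor $\rho: \FCat\rightarrow\mathcal{G}$ is conservative and preserves colimits.
Its left adjoint $\lambda$ is symmetric monoidal, so that $\rho$ is lax symmetric monoidal.
The image of the unit is the monoid algebra
\begin{equation*}
\rho(\unit) = \Lambda = \FF_p[\QQ_{\geq 0}^m] = \bigcup_{r\geq 1}\FF_p[x_1^{1/r},\dots,x_m^{1/r}],
\end{equation*}
and the natural map $\Lambda\otimes Y\rightarrow\rho\lambda(Y)$ is an equivalence for all $Y\in\mathcal{G}$.
\end{constr}

The next lemma is the place where we use that the characteristic is positive in this section.

\begin{lemm}\label{lemm:perfect}
The natural map $\int_X\rho(A)\rightarrow\rho(\int_X A)$ is an equivalence for all $A\in\Alg(\FCat)$.
\end{lemm}

\begin{proof}
The Hochschild homology of $\Lambda$ is the colimit over $r$ of the modules of differential forms of the algebras $\FF_p[x_1^{1/r},\dots,x_m^{1/r}]$.
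The form $d(x_i^{1/r})$ vanishes at the stage $pr$. Hence $S^1\otimes\Lambda\rightarrow\Lambda$ is an equivalence.
This means that every space of morphisms of $E_\infty$-algebras $\Map(\Lambda,\Lambda')$ is equivalent to its free loop space by the inclusion of constant loops, and therefore is discrete.
Since $X$ is connected, we deduce from~(F3) that $\int_X\Lambda\rightarrow\Lambda$ is an equivalence.

For $A = \lambda(A')$, the map of the lemma is identified, by~(F1), with the map $\int_X\Lambda\otimes\int_X A'\rightarrow\Lambda\otimes\int_X A'$, and is an equivalence.
The functor $\rho: \Alg(\FCat)\rightarrow\Alg(\mathcal{G})$ is conservative and preserves sifted colimits,
so that every $A$ is the geometric realization of a simplicial object whose terms have the form $\lambda(A')$.
Both sides of our map preserve geometric realizations, and the lemma follows.
\end{proof}

We call cube a functor from the poset of subsets of $[m]$ to $\DCat$. We equip cubes with the termwise tensor product.
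For $d\in\QQ^m$, we set $\supp(d) = \{i\mid d_i\neq 0\}$.

\begin{lemm}\label{lemm:cubes}
There is a symmetric monoidal functor $\Phi$ from cubes to $\FCat$, which preserves colimits, such that $\Phi F(d) = F(\supp d)$ for $d\geq 0$ and $\Phi F(d) = 0$ otherwise.
\end{lemm}

\begin{proof}
We take the restriction along the map of ordered monoids $\supp: (\QQ_{\geq 0}^m,+)\rightarrow(2^{[m]},\cup)$, followed by the left Kan extension to $\QQ^m$.
Both functors preserve colimits, and the second one is symmetric monoidal.
The termwise tensor product of cubes is the Day convolution product for $\cup$, so that the first functor is lax symmetric monoidal. It preserves the unit, which is a constant functor.
We are left to check that the structure map
\begin{equation*}
\colim_{a,b\geq 0,\ a+b\leq d} F(\supp a)\otimes F'(\supp b)\rightarrow F(\supp d)\otimes F'(\supp d)
\end{equation*}
is an equivalence.
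For $S,S'\subset\supp d$, the poset of the indices $(a,b)$ such that $S\subset\supp a$ and $S'\subset\supp b$ contains $(d/2,d/2)$ and is closed under coordinatewise minima, and hence is weakly contractible.
The map $(a,b)\mapsto(\supp a,\supp b)$ is therefore cofinal in the poset of the pairs of subsets of $\supp d$, whose terminal object is $(\supp d,\supp d)$.
\end{proof}

\begin{prop}\label{prop:limits}
Let $B: I\rightarrow\Alg(\DCat)$ be a diagram indexed by a nonempty finite poset. There is a weight graded disc algebra $A$ such that
\begin{equation*}
\Bigl(\int_X A\Bigr)_0\simeq\lim_{i\in I}\int_X B(i)
\end{equation*}
for every connected closed manifold $X$.
\end{prop}

\begin{proof}
We first reduce the problem to a cube. We identify the underlying set of $I$ with $[m]$.
For $S\subset[m]$, we set $B_S = B(\max S)$ if $S$ is a nonempty chain of $I$,
we take the terminal algebra $B_S = 0$ if $S$ is not a chain, and the initial algebra if $S = \varnothing$.
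We get a disc algebra $B_\bullet$ in cubes, whose factorization homology is the cube $F(S) = \int_X B_S$.
We have $\int_X 0 = 0$ by~(F3). Hence, the restriction of $F$ to the nonempty subsets is a right Kan extension from the poset of nonempty chains.
The restriction along the map $\max$, from this poset to $I$, preserves limits, because the nonempty chains of each $I_{\leq i}$ form a weakly contractible poset. We obtain
\begin{equation*}
\lim_{S\neq\varnothing}F(S)\simeq\lim_{i\in I}\int_X B(i).
\end{equation*}

We then remove the origin from our affine space. Let $e_S\in\QQ^m$ be the indicator vector of $S$.
Let $\unit_S\in\FCat$ be the functor with the value $\FF_p$ on the vectors $d$ such that $d_i\geq 0$ for all $i\notin S$, and with the value $0$ elsewhere.
This object is a sequential colimit of translates of the unit, and we have
\begin{equation*}
(\unit_S\otimes Y)(d) = \colim_{t\rightarrow\infty}Y(d+te_S)
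\end{equation*}
for all $Y\in\FCat$. In particular, we have $\unit_S\otimes\unit_T = \unit_{S\cup T}$. We set $\unit' = \lim_{S\neq\varnothing}\unit_S$.
For $T\neq\varnothing$, the diagram $S\mapsto\unit_T\otimes\unit_S$ is constant in one direction, so that $\unit_T\rightarrow\unit_T\otimes\unit'$ is an equivalence.
We take the limit over $T$ and we get that $\unit'\rightarrow\unit'\otimes\unit'$ is an equivalence.
Thus $\unit'$ is an idempotent $E_\infty$-algebra~\cite[\S 4.8.2]{Lurie}, and $\int_X\unit'\simeq\unit'$ by~(F3).

Let $A' = \rho(\unit'\otimes\Phi B_\bullet)$. By Lemmas~\ref{lemm:perfect} and~\ref{lemm:cubes}, we have $\int_X A'\simeq\rho(\unit'\otimes\Phi F)$.
The component of degree $d\in\QQ^m$ of this object is $\lim_{S\neq\varnothing}F_d(S)$, where
\begin{equation*}
F_d(S) = \begin{cases} F(S\cup\supp d), & \text{if $S$ contains all $i$ such that $d_i<0$}, \\ 0, & \text{otherwise}. \end{cases}
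\end{equation*}
We have $F_0 = F$. Assume that $d$ has a negative coordinate and a positive coordinate $d_j$.
Then $F_d(\varnothing) = 0$ and the cube $F_d$ is constant in the direction $j$, so that $\lim_{S\neq\varnothing}F_d(S)\simeq F_d(\varnothing) = 0$.

We finally define $A$ by regrading $A'$ with the weight $w = d_1+\dots+d_m$. This operation is symmetric monoidal and preserves colimits.
Every nonzero vector of weight $0$ has coordinates of both signs. Hence, only $d = 0$ contributes to $(\int_X A)_0$.
\end{proof}

\subsection{The algebras associated to a finite diagram of discs}

Let $\UCat$ be the set of the nonempty open subsets $U\subset M$ which belong to $\Disc$.
We write $U\leq V$ when $U\subset V$ and the map $\pi_0U\rightarrow\pi_0V$ is surjective.
We need this surjectivity condition to make the algebras of our next construction functorial. We check first that this poset is enough to compute $R(M,N)$.

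\begin{lemm}\label{lemm:Ran}
The functor $\UCat\rightarrow\Disc_{/M}$ is cofinal.
\end{lemm}

\begin{proof}
We use the following form of the Seifert--van Kampen theorem~\cite[Theorem A.3.1]{Lurie}:
a space is the homotopy colimit of a diagram of open subsets as soon as, for each point, the indices of the subsets which contain this point form a weakly contractible category.

We have to prove that $\colim_{V\in\UCat}\Emb(U,V)\rightarrow\Emb(U,M)$ is an equivalence for all $U\in\Disc$,
since the fibers of this map are the realizations of the comma categories which occur in the cofinality criterion.
This map is a base change of $\colim_V\Conf_k(V)\rightarrow\Conf_k(M)$, where $k$ is the number of components of $U$.
Hence, it suffices to prove that the poset $\UCat_T = \{V\in\UCat\mid T\subset V\}$ is weakly contractible for every finite subset $T\subset M$.

Let $\Ran(M)_T$ be the space of the nonempty finite subsets of $M$ which contain $T$.
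This space is weakly contractible, and so is its analogue for any connected manifold~\cite[\S 5.5.1]{Lurie}.
For $V\in\UCat_T$, let $O_V\subset\Ran(M)_T$ be the open set of the subsets which are contained in $V$ and meet all its components $V_i$.
We have $O_V\subset O_{V'}$ for $V\leq V'$, and $O_V = \prod_i\Ran(V_i)_{T\cap V_i}$ is weakly contractible.
For $S\in\Ran(M)_T$, the poset $\{V\mid S\in O_V\}$ is cofiltered, as we see by taking small balls around the points of $S$.
Hence $|\UCat_T|\simeq\colim_V O_V\simeq\Ran(M)_T$ is contractible.
\end{proof}

\begin{constr}\label{constr:square-free}
For $U\in\UCat$ and $T\subset\pi_0U$, we denote by $U_T$ the union of the components which belong to $T$. We consider the pointed space
\begin{equation*}
\Bigl(\coprod_{T\subset\pi_0U}\Emb(U_T,\RR^n)\Bigr)_+.
\end{equation*}
We make $e\in\Emb(\coprod_r\RR^n,\RR^n)$ act on embeddings $y_i: U_{T_i}\rightarrow\RR^n$ by taking $e\circ(y_1\amalg\dots\amalg y_r)$ when the subsets $T_i$ are pairwise disjoint,
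and the base point otherwise. We get a disc algebra for the smash product.
We denote by $A_U\in\Alg(\DCat)$ its reduced chain complex.

Let $U\leq V$ and let $\pi: \pi_0U\rightarrow\pi_0V$ be the induced surjection. We can restrict an embedding of $V_T$ to $U_{\pi^{-1}T}$.
Subsets of $\pi_0V$ are disjoint if and only if their preimages are disjoint, so that this restriction is a morphism of algebras.
We accordingly have a functor $U\mapsto A_U$ on $\UCat^{op}$.
\end{constr}

\begin{lemm}\label{lemm:square-free}
\begin{enumerate}
\item
The homology of $\int_X A_U$ vanishes in negative degrees and is finite dimensional in each degree.
\item
We have a splitting $\int_X A_U\simeq C_*(E_X(U);\FF_p)\oplus Z_X(U)$, natural in $U\in\UCat$, such that the unit of $A_U$ lands in $Z_X(U)$.
\item
If $U$ is a single disc, then $H_0(\int_X A_U)$ has dimension $2$, and $H_0(Z_X(U))$ is spanned by the unit.
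\end{enumerate}
\end{lemm}

\begin{proof}
The complex underlying $A_U$ has the properties of the first assertion, and these properties are preserved by two-sided bar constructions.
We use~(F2) to get them for the manifolds $S^j\times\RR^{n-j}$, by induction on $j$, and then for $X$, by induction on a handle decomposition.

The value of $A_U$ on $W\in\Disc$ is the reduced chain complex of the space
\begin{equation*}
\Bigl(\coprod_{(T_w)}\prod_{w\in\pi_0W}\Emb(U_{T_w},W_w)\Bigr)_+,
\end{equation*}
where $(T_w)$ runs over the families of subsets of $\pi_0U$ indexed by $\pi_0W$.
To such a family, we associate the multiplicity function $u\mapsto\sharp\{w\mid u\in T_w\}$ on $\pi_0U$.
An embedding $W\rightarrow W'$ either preserves this function or sends our point to the base point.
The restriction map of a relation $U\leq V$ composes this function with a surjection.
Hence, the families with constant multiplicity $1$ span a wedge summand, and both this summand and its complement are natural in $U$ and $W$.
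This summand is $\Emb(U,W)_+$, and the unit has multiplicity $0$. We take the colimit over $W$ to get the second assertion.

If $U$ is a disc, then $H_0(A_U)$ is the commutative algebra $\FF_p[\epsilon]/(\epsilon^2)$.
We have $H_0(\int_X A_U) = H_0(X\otimes H_0(A_U)) = \FF_p[\epsilon]/(\epsilon^2)$ since $X$ is connected. The last assertion follows.
\end{proof}

\begin{prop}\label{prop:parity}
If $R(M,N)$ is acyclic, then there is a diagram $B: I\rightarrow\Alg(\DCat)$, indexed by a finite poset, such that the number
\begin{equation*}
\beta(X) = \dim H_{-1}\Bigl(\lim_{i\in I}\int_X B(i)\Bigr)
\end{equation*}
is finite and even for $X = M$, and is finite and odd for $X = N$.
\end{prop}

\begin{proof}
We fix a disc $U_0\in\UCat$.
By Lemma~\ref{lemm:Ran}, the complex $R(M,N)$ is the filtered colimit of the complexes $\colim_{U\in K}C^*(E_N(U))$, where $K$ runs over the finite subposets of $\UCat$ which contain $U_0$.
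Hence, we can pick $K$ such that the class $1\in H^0(E_N(U_0))$ vanishes in the cohomology of $\colim_{U\in K}C^*(E_N(U))$.
We consider the map
\begin{equation*}
\theta_X: H_0\Bigl(\lim_{U\in K^{op}}C_*(E_X(U))\Bigr)\rightarrow H_0(E_X(U_0)) = \FF_p.
\end{equation*}
We have $\theta_N = 0$, by linear duality.
On the other hand, the inclusions $U\subset M$ define a point of $\lim_{U\in K^{op}}E_M(U)$, so that $\theta_M$ is surjective.

We set $T_X = \lim_{U\in K^{op}}\int_X A_U$ and $F_X = \int_X A_{U_0}$. Let $r(X)$ be the rank of the map $H_0(T_X)\rightarrow H_0(F_X)$.
The unit belongs to the image of this map. Lemma~\ref{lemm:square-free} therefore gives $r(X) = 1+\operatorname{rank}\theta_X$, so that $r(M) = 2$ and $r(N) = 1$.

Let $I$ be the poset formed by two copies of $K^{op}$ and by an extra element $\infty$, which we put above the elements $U\leq U_0$ of both copies (for the order of $K^{op}$).
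We have a monotone map $I\rightarrow K^{op}$ which is the identity on each copy and carries $\infty$ to $U_0$. Let $B$ be the composite of this map with $U\mapsto A_U$.
The nerve of $I$ is the union of the nerves of two subposets $K^{op}\cup\{\infty\}$, which meet in $\infty$.
The limit over each of them is $T_X$, because the elements of $K^{op}$ below $\infty$ have a maximum. Hence
\begin{equation*}
\lim_{i\in I}\int_X B(i)\simeq T_X\times_{F_X}T_X.
\end{equation*}
The complex $T_X$ has finite dimensional homology in each degree, since $K$ is finite. We also have $H_{-1}(F_X) = 0$ and $\dim H_0(F_X) = 2$.
The Mayer--Vietoris sequence gives
\begin{equation*}
\beta(X) = 2\dim H_{-1}(T_X) + 2 - r(X),
\end{equation*}
and the proposition follows.
\end{proof}

\subsection{The comparison theorem and the case of exotic spheres}

We can now establish our first main result.

\begin{thm}\label{thm:main}
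Let $M$ and $N$ be simply connected closed oriented smooth manifolds of dimension $n\geq 3$. Let $p$ be a prime. The following assertions are equivalent:
\begin{enumerate}
\item\label{main:groups}
The vector spaces $H_i((\int_M A)_w)$ and $H_i((\int_N A)_w)$ are isomorphic for all weight graded disc algebras $A$ over $\FF_p$, all degrees $i$ and all weights $w$.
\item\label{main:functors}
The functors $\int_M,\int_N: \Alg(\DCat(\FF_p))\rightarrow\DCat(\FF_p)$ are equivalent.
\item\label{main:complex}
The complex $R(M,N)$ is not acyclic.
\item\label{main:presheaves}
The presheaves $(E_M)^{\wedge}_p$ and $(E_N)^{\wedge}_p$ are equivalent.
\end{enumerate}
If these assertions fail, then there is a weight graded disc algebra $A$ such that the dimension of $H_{-1}((\int_X A)_0)$ is finite and even for $X = M$, and is finite and odd for $X = N$.
\end{thm}

\begin{proof}
The implication $(\ref{main:complex})\Rightarrow(\ref{main:presheaves})$ is Theorem~\ref{thm:acyclic}.
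If~(\ref{main:presheaves}) holds, then the presheaves of complexes $C_*(E_M;\FF_p)$ and $C_*(E_N;\FF_p)$ are equivalent by~(C1).
The complex $\int_X A$ is the coend of $C_*(E_X;\FF_p)$ and $A$, so that we get~(\ref{main:groups}) and~(\ref{main:functors}).

Assume that~(\ref{main:complex}) fails. The diagram $B$ of Proposition~\ref{prop:parity} shows that~(\ref{main:functors}) fails.
We apply Proposition~\ref{prop:limits} to this diagram to get an algebra $A$ with the property stated in the theorem, and hence~(\ref{main:groups}) fails too.
\end{proof}

We combine this theorem with Proposition~\ref{prop:cokerJ} to get the following statement.

\begin{cor}\label{cor:spheres}
Let $\Sigma$ be a homotopy $n$-sphere such that $[\Sigma]\in\coker J$ has a nonzero $p$-component.
There is a weight graded disc algebra $A$ over $\FF_p$ such that $H_{-1}((\int_{S^n}A)_0)$ has finite even dimension and $H_{-1}((\int_\Sigma A)_0)$ has finite odd dimension.\qed
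\end{cor}

The exotic $8$-sphere satisfies this assumption for $p = 2$.
For $p$ odd, the cokernel of $J$ contains the element $\beta_1$, of order $p$, in dimension $n = 2p^2-2p-2$, and this element is the class of a homotopy sphere by~(S3).

\begin{remark}
The linear dual of $R(M,N)$ is the limit of the embedding calculus tower of the functor $C_*(\Emb(-,N);\FF_p)$, evaluated on $M$.
For a sphere $\Sigma$ as in the corollary and $M = S^n$, this limit vanishes for $N = \Sigma$ and does not vanish for $N = S^n$.
Thus, the tangential homotopy invariance of the layers of this tower~\cite{Malin} does not extend to the tower itself.
\end{remark}

\section{The classification by integral factorization homology}\label{sec:integral}

We now work over $\ZZ$. We prove in the first subsection that the symmetric monoidal structure of the functor $\int_M$ determines the $E_\infty$-Hopf comodule of $M$.
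We go back to spaces in the second subsection.

\subsection{The recovery of the $E_\infty$-Hopf comodule}

We use the following description of free algebras, which is functorial on the whole category of discs.

\begin{constr}\label{constr:free}
For $U\in\Disc$, let $L_U\in\Alg(\Spc)$ be the algebra which corepresents the functor $B\mapsto B(U)$.
This algebra depends contravariantly on $U$ and comes with a natural map $\Emb(U,-)\rightarrow L_U$ of functors on $\Disc$.
If $U$ has $k$ components, then $L_U$ is the free disc algebra on $k$ points, so that
\begin{equation*}
L_U(W)\simeq\coprod_{d\in\NN^k}\Emb\Bigl(\coprod_{d_1+\dots+d_k}\RR^n,W\Bigr)_{h\Sigma_{d_1}\times\dots\times\Sigma_{d_k}},
\end{equation*}
where $\Sigma_r$ denotes the symmetric group. The space $\int_M L_U$ is given by the same formula, with $M$ in place of $W$.
Hence, we have $\pi_0(\int_M L_U) = \NN^k$, and the natural map $E_M(U)\rightarrow\int_M L_U$ is the inclusion of the component $d = (1,\dots,1)$.
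\end{constr}

\begin{lemm}\label{lemm:recovery}
An equivalence between the symmetric monoidal functors $\int_M,\int_N: \Alg(\DCat(\ZZ))\rightarrow\DCat(\ZZ)$
induces an equivalence of $E_\infty$-Hopf comodules $C^*(E_N;\ZZ)\simeq C^*(E_M;\ZZ)$.
\end{lemm}

\begin{proof}
The monoidal structure of $\Alg(\Spc)$ is cartesian. Hence, the chain algebra $C_*(B)$ of any $B\in\Alg(\Spc)$ is naturally an $E_\infty$-coalgebra in $\Alg(\DCat(\ZZ))$,
and the image of this coalgebra under $\int_M$ is $C_*(\int_M B)$.
Our assumption therefore gives equivalences of $E_\infty$-coalgebras
\begin{equation*}
\phi_B: C_*\Bigl(\int_M B\Bigr)\xrightarrow{\simeq}C_*\Bigl(\int_N B\Bigr),
\end{equation*}
natural in $B$.

The group-like elements of $H_0$ are the classes of the components. Hence $\phi_{L_U}$ induces a permutation $\sigma_U$ of $\NN^k$.
For $d\in\NN^k$, we pick a morphism $L_{\RR^n}\rightarrow L_U$ which carries the generator into the component $d$.
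This morphism induces the map $j\mapsto jd$ on components, so that $\sigma_U(d) = \sigma_{\RR^n}(1)\,d$ by naturality.
The surjectivity of $\sigma_{\RR^n}$ forces $\sigma_{\RR^n}(1) = 1$, and all $\sigma_U$ are identity maps.

We now dualize. The morphism $C^*(\int_N L_U)\rightarrow C^*(E_N(U))$ is the localization at the idempotent of the component $(1,\dots,1)$, and similarly for $M$.
We just checked that the dual of $\phi_{L_U}$ matches these idempotents.
The space of factorizations of a morphism through a localization is empty or contractible.
Hence, the induced equivalences $C^*(E_N(U))\rightarrow C^*(E_M(U))$ assemble into an equivalence of functors on $\Disc$.
\end{proof}

\subsection{The classification theorem}

We apply the result of the appendix termwise to get our second main result.

\begin{thm}\label{thm:integral}
Let $M$ and $N$ be simply connected closed oriented smooth manifolds of dimension $n\geq 5$.
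If the symmetric monoidal functors $\int_M,\int_N: \Alg(\DCat(\ZZ))\rightarrow\DCat(\ZZ)$ are equivalent,
then $M$ is diffeomorphic to $N\#\Sigma$ for some $\Sigma\in bP_{n+1}$, and in particular is homeomorphic to $N$.
For $n$ even, these symmetric monoidal functors are equivalent if and only if $M$ and $N$ are diffeomorphic.
\end{thm}

\begin{proof}
The equivalence of Lemma~\ref{lemm:recovery} is adjoint to a map of presheaves
\begin{equation*}
E_M(U)\rightarrow\Map_{\CAlg(\ZZ)}(C^*(E_N(U);\ZZ),\ZZ).
\end{equation*}
We compose this map with the natural transformation of Proposition~\ref{prop:Mandell} to get a map $E_M\rightarrow E_N$.
The second assertion of Lemma~\ref{lemm:duality} then provides the data required in~(S2). We use~(S3) when $n$ is even.
\end{proof}

\begin{appendix}

\renewcommand{\thesubsubsection}{\thesection.\arabic{subsubsection}}

\section{The naturality of Mandell's integral retraction}
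\setcounter{subsubsection}{0}

The result of this appendix is essentially due to Mandell~\cite{MandellIntegral}.
We need it in the form of a natural transformation of $\infty$-functors, and we explain how to deduce this form from statements about individual spaces.

\begin{recoll}[The points of cochain algebras]
Let $\mathcal{N}$ be the $\infty$-category of the connected nilpotent spaces of finite type.
For $Y\in\mathcal{N}$, we set $\widehat{Y} = \prod_p Y^{\wedge}_p$, and we denote by $\widehat{\mathcal{N}}\subset\Spc$ the full subcategory of the spaces of this form.
We also set $\widehat{\ZZ} = \prod_p\ZZ_p$ and $\Ad = \QQ\otimes\widehat{\ZZ}$. For a commutative ring $\kk$, we write
\begin{equation*}
Y(\kk) = \Map_{\CAlg(\ZZ)}(C^*(Y;\ZZ),\kk).
\end{equation*}
We have $C^*(Y;\ZZ)\otimes\widehat{\ZZ}\simeq C^*(\widehat{Y};\widehat{\ZZ})$.
Hence, if $\kk$ is a $\widehat{\ZZ}$-algebra, then $Y(\kk)$ is the value on $\widehat{Y}$ of a functor defined on $\widehat{\mathcal{N}}$,
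and the evaluation of cochains gives a natural map $c: \widehat{Y}\rightarrow Y(\widehat{\ZZ})$. We use the following results:
\begin{enumerate}
\item[(M1)]
The map $Y\rightarrow Y(\bar{\FF}_p)$ is a $p$-completion~\cite{Mandell}.
\item[(M2)]
The map $Y(\ZZ_p)\rightarrow Y(\FF_p)$ is an equivalence~\cite{MandellIntegral}.
\item[(M3)]
The maps $Y\rightarrow Y(\QQ)$ and $\widehat{Y}\rightarrow Y(\Ad)$ are rationalizations~\cite{MandellIntegral}.
\end{enumerate}
By~(M3), Sullivan's arithmetic square~\cite{Sullivan} reads $Y\simeq Y(\QQ)\times_{Y(\Ad)}\widehat{Y}$.
\end{recoll}

\begin{prop}\label{prop:Mandell}
There is a natural transformation $Y(\ZZ)\rightarrow Y$ of functors $\mathcal{N}\rightarrow\Spc$.
\end{prop}

\begin{proof}
The ring $\FF_p$ is the algebra of homotopy fixed points of the action of $\ZZ$ on $\bar{\FF}_p$ by the Frobenius automorphism, so that $Y(\FF_p)\simeq Y(\bar{\FF}_p)^{h\ZZ}$.
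The map $\widehat{Y}\rightarrow Y(\bar{\FF}_p)$ is equivariant for the trivial action on its source, and is a $p$-completion by~(M1).
Hence $Y(\FF_p)$ is the free loop space of the $p$-completion of $\widehat{Y}$, naturally in $\widehat{Y}$.
We take the product over all primes and we use~(M2) to get an equivalence of functors on $\widehat{\mathcal{N}}$:
\begin{equation*}
Y(\widehat{\ZZ})\simeq\Map(S^1,\widehat{Y})\simeq\Map(\widehat{S^1},\widehat{Y}).
\end{equation*}
Let $e: Y(\widehat{\ZZ})\rightarrow\widehat{Y}$ be the evaluation at the base point, and let $q: Y(\widehat{\ZZ})\rightarrow Y(\Ad)$ be the extension of scalars.

By the Yoneda lemma, the space of the natural transformations $Y(\widehat{\ZZ})\rightarrow Y(\Ad)$ on $\widehat{\mathcal{N}}$ is $S^1(\Ad)$.
This space is a $K(\Ad,1)$ by~(M3), and in particular is connected. We can therefore pick a natural homotopy $q\simeq q\circ c\circ e$.
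This homotopy makes $e$ a map over $Y(\Ad)$. We have $\ZZ\simeq\QQ\times_{\Ad}\widehat{\ZZ}$ in $\CAlg(\ZZ)$, and we obtain the natural map
\begin{equation*}
Y(\ZZ)\simeq Y(\QQ)\times_{Y(\Ad)}Y(\widehat{\ZZ})\rightarrow Y(\QQ)\times_{Y(\Ad)}\widehat{Y}\simeq Y.\qedhere
\end{equation*}
\end{proof}

\end{appendix}

\end{document}
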